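\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcorollary}[alphtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tame}{\mathrm{tame}}
\newcommand{\Ga}{\mathbb{G}_a}

\title[Maximal abelian extensions of function fields]{On the failure of largeness for maximal abelian extensions of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal abelian extension of a global function field is not large in the sense of Pop.
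This gives a negative answer to the function field analogue of the question whether $\mathbb{Q}^{\ab}$ is large.
For function fields in at least two variables over a perfect field of characteristic $p$, we prove the same for the maximal nilpotent and the maximal tame extension.
In particular, there are quadratically closed fields which are not large.
The proofs exhibit explicit one-dimensional unipotent groups whose only point over these fields is the origin.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

In this note we construct curves over global function fields which have exactly one point over the maximal abelian extension.
Our interest in such curves comes from Pop's notion of a \emph{large} (or \emph{ample}) field \cite{Pop96}.
A field $M$ is large if every smooth integral curve over $M$ which has an $M$-point has infinitely many.
Pop showed that if $\mathbb{Q}^{\ab}$ is large, then its absolute Galois group is free, as conjectured by Shafarevich.
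Whether $\mathbb{Q}^{\ab}$ is large is a well-known open problem; see \cite{BSF, Pop14}.
We settle the corresponding problem for global fields of positive characteristic.

Throughout, $k$ is a perfect field of characteristic $p>0$.
By a \emph{function field} over $k$ we mean a finitely generated extension $K$ of $k$ of positive transcendence degree, and we write $K^{\ab}$ for its maximal abelian extension.
Every infinite finitely generated field of characteristic $p$ is a function field over $\mathbb{F}_p$.

\begin{alphtheorem}\label{thm_abelian}
Let $K$ be a function field over $k$.
Then there is a smooth geometrically integral affine curve over $K$ which has exactly one $K^{\ab}$-point.
Neither $K^{\ab}$ nor any finite extension of it is large.
\end{alphtheorem}

In higher transcendence degree, we can also handle towers of unbounded length.
Let $X$ be a normal projective variety over $k$ with function field $K$.
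We call a finite separable extension $L/K$ \emph{tame over $X$} if, for every prime divisor $D \subseteq X$, every extension of $\ord_D$ to $L$ has ramification index prime to $p$ and separable residue field extension.
The union of these fields inside a separable closure of $K$ is a Galois extension of $K$.
It depends on $X$, and we denote it by $K^{\tame}$.
For a field $M$, we write $M(p)$ for its maximal pro-$p$ Galois extension.

\begin{alphtheorem}\label{thm_tame}
Let $X$ be a normal projective variety over $k$ of dimension at least two, with function field $K$.
Then there is a smooth geometrically integral affine curve over $K$ which has exactly one point over $K^{\tame}(p)$.
No field between $K$ and $K^{\tame}(p)$ is large.
\end{alphtheorem}

Another question in the subject is whether a field which is closed under extracting roots has to be large; see \cite{BSF}.
Theorem~\ref{thm_tame} shows that it is not enough to have all roots of order prime to the characteristic.

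\begin{alphcorollary}\label{cor_closed}
Let $K$ be a function field over $k$ of transcendence degree at least two.
\begin{enumerate}
\item The maximal pronilpotent extension of $K$ is not large.
\item There is a Galois extension $M$ of $K$ which is not large, in which every element is an $n$-th power for every $n$ prime to $p$, and over which every polynomial of degree less than $p$ splits.
\end{enumerate}
In particular, in every odd characteristic there is a quadratically closed field which is not large.
\end{alphcorollary}

Our curves are identity components of closed subgroups $U$ of $\Ga^3$.
As $U$ is killed by $p$, the vanishing of its group of points persists in Galois extensions of $p$-power degree.
This removes the need to control wild ramification, and reduces all of the above to the following explicit statement.

\begin{alphtheorem}\label{thm_groups}
Let $K$ be a function field over $k$.
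\begin{enumerate}
\item Suppose that $K$ has transcendence degree one, and let $t \in K \setminus K^p$.
If $q$ is a sufficiently large power of $p$, then the subgroup $U \subseteq \Ga^3$ defined by
\begin{equation}\label{eq_first}
x = t^2(x^q + t y^q), \qquad x + y = y^q + t z^q
\end{equation}
satisfies $U(L) = 0$ for every finite abelian extension $L/K$ of degree prime to $p$.
For $K = k(t)$, it suffices that $q \geq 19$.
\item Suppose that $K$ is the function field of a normal projective variety $X$ of dimension at least two, and let $t_1, t_2$ be part of a separating transcendence basis of $K/k$.
If $s$ is a sufficiently large integer, then the subgroup $U \subseteq \Ga^3$ defined by
\begin{equation}\label{eq_second}
x = x^p + t_1 y^p + t_2 z^p, \qquad y - t_1^s x = y^p - t_1 z^p
\end{equation}
satisfies $U(L) = 0$ for every finite extension $L/K$ which is tame over $X$.
\end{enumerate}
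\end{alphtheorem}

To prove the first part, we decompose a point of $U(L)$ into eigenvectors for the Galois group.
Each nonzero eigenvector determines a point of the projective plane which is rational over the base, and Frobenius arranges these points in cycles.
We show that heights would have to increase along such a cycle.
The discriminant of $L$ plays no role in this argument.
For the second part, we observe that a pole of a point of $U(L)$ forces both $t_1$ and $t_2$ to become $p$-th powers in the residue field.
For tame extensions, this can only happen above a fixed finite set of divisors of $X$, and the product formula then gives a contradiction.

The next remarks describe the limits of the method.

\begin{remark}
It is essential that our fields are imperfect, since over a perfect field the identity component of $U$ is isomorphic to $\Ga$.
Thus, we obtain no information on $\mathbb{Q}^{\ab}$, on the perfect closure of $K^{\ab}$, or on fields which are closed under all roots including $p$-th roots.
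\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm_tame} needs the residue fields of divisors on $X$ to be imperfect, which excludes curves.
We do not know whether the maximal pronilpotent extension of $\mathbb{F}_p(t)$ is large.
The order of the two steps in $K^{\tame}(p)$ also matters, because an Artin--Schreier extension can induce an inseparable extension of residue fields.
For this reason, our argument does not cover the maximal solvable extension of $K$.
\end{remark}

\begin{remark}
Koenigsmann's conjecture predicts that an infinite field $M$ with finitely generated absolute Galois group is large; see \cite{JK, BSF}.
Our groups cannot give a counterexample.
Indeed, we will see that $z \colon U \to \Ga$ is an \'etale homomorphism, so that it is surjective with finite \'etale kernel $\Lambda$.
If such a field $M$ contains $K$, then the cokernel of $U(M) \to M$ embeds into the finite group $H^1(M, \Lambda)$, and hence $U(M)$ is infinite.
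\end{remark}

\subsection{Relation to other work}

Let $K$ be a global function field.
Harbater \cite{Harbater} proved that the absolute Galois group of $K^{\ab}$ is free, so that the Galois-theoretic conclusion one would draw from largeness does hold for this field.
In the other direction, the theorem of Frey and Prestel \cite[Section~11.5]{FJ} implies that $K^{\ab}$ is not pseudo algebraically closed.
As pseudo algebraically closed fields are large, Theorem~\ref{thm_abelian} strengthens this fact.

Infinite algebraic extensions of $\mathbb{Q}$ which are not large have been obtained from abelian varieties of finite rank, see Fehm--Petersen \cite{FP} and Mazur--Rubin \cite{MR}.
Johnson and Ye \cite{JY} constructed non-large fields by model-theoretic means.
To our knowledge, no quadratically closed example was known.
Corollary~\ref{cor_closed} may also be compared with the theorem of Colliot-Th\'el\`ene and Jarden that a field whose absolute Galois group is a pro-$\ell$ group is large \cite{CT, Jarden}.
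For the role in model theory of fields with a large finite extension, we refer to \cite{KMW}.

The identity components of our groups are forms of the additive group, as studied by Russell \cite{Russell}.
It is classical that such groups tend to have few points over a fixed global function field.
Oesterl\'e \cite{Oesterle} proved finiteness for wound unipotent groups of dimension less than $p-1$, and Voloch \cite{Voloch} proved it for curves whose genus drops under inseparable base change.
The idea of differentiating the defining equations in order to bound poles belongs to this circle of results.
What is needed here in addition are estimates which do not depend on the extension $L$.
The use of growing heights to constrain periodic points goes back to Northcott \cite{Northcott}.

\section{Proof of the main results}

We begin with two facts which hold for both families of groups.

\begin{lemma}\label{lem_group}
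Let $U$ be the group defined by \eqref{eq_first} or by \eqref{eq_second}.
\begin{enumerate}
\item The homomorphism $z \colon U \to \Ga$ is \'etale, and the identity component $U^0$ is a smooth geometrically integral affine curve over $K$.
\item If $M$ is an extension of $K$ with $U(M) = 0$, then $U(M(p)) = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The defining polynomials are additive, so $U$ is a closed subgroup scheme of $\Ga^3$.
Their Jacobian matrix with respect to $x, y$ is
\[ \begin{pmatrix} 1 & 0 \\ 1 & 1 \end{pmatrix} \qquad \text{or} \qquad \begin{pmatrix} 1 & 0 \\ -t_1^s & 1 \end{pmatrix}, \]
respectively.
Hence $z$ is \'etale and $U$ is smooth of dimension one.
A smooth connected algebraic group is geometrically integral, which proves (1).

Now suppose that $P \in U(M(p))$ is nonzero.
It is defined over a finite Galois extension of $M$ whose Galois group $\Gamma$ is a $p$-group.
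The conjugates of $P$ span a nonzero finite $\mathbb{F}_p$-vector space $V \subseteq U(M(p))$.
We have $\# V^\Gamma \equiv \# V \equiv 0 \pmod p$, so that $V^\Gamma \neq 0$.
As $V^\Gamma \subseteq U(M)$, this proves (2).
\end{proof}

For function fields in one variable, we use the standard height on projective space.

\begin{definition}
Let $k$ be algebraically closed and let $K$ be the function field of a smooth projective curve over $k$.
We identify the closed points of this curve with their normalized valuations $v$.
For a nonzero vector $Q = (a_1, \dots, a_r) \in K^r$, we put
\[ v(Q) := \min_i v(a_i) \qquad \text{and} \qquad h(Q) := -\sum_v v(Q). \]
\end{definition}

The height $h(Q)$ is a nonnegative integer, and it does not change when $Q$ is multiplied by an element of $K^\times$.
It vanishes if and only if $Q$ is proportional to a vector in $k^r$.
Given $t \in K \setminus K^p$ and a power $q > 1$ of $p$, we write
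\[ \lambda(x,y,z) := (x,\ x+y), \qquad \Phi(x,y,z) := \bigl(t^2(x^q + t y^q),\ y^q + t z^q\bigr), \]
so that \eqref{eq_first} reads $\lambda = \Phi$.
The next lemma says that $\Phi$ increases heights.

\begin{lemma}\label{lem_height}
Let $k$ be algebraically closed, let $K$ be a function field over $k$ of transcendence degree one, and let $t \in K \setminus K^p$.
There is a constant $c \geq 1$, depending only on $K$ and $t$, with the following property.
For every power $q \geq 4$ of $p$ and every nonzero $Q \in K^3$, we have $\Phi(Q) \neq 0$ and
\[ h(\Phi(Q)) \geq \frac{q}{2}\, h(Q) - c. \]
For $K = k(t)$, one can take $c = 8$.
\end{lemma}
\begin{proof}
Write $Q = (x,y,z)$ and put $F := x^q + t y^q$ and $G := y^q + t z^q$.
As $t$ is not a $p$-th power, $F = 0$ implies $x = y = 0$, and $G = 0$ implies $y = z = 0$.
Thus $\Phi(Q) = (t^2 F, G)$ is nonzero.
Let $S$ be the finite set of zeros and poles of $t$ and of the nonzero differential $dt$, and put
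\[ c_0 := \sum_{v \in S} \bigl(1 + |v(dt)| + |v(t)|\bigr), \qquad \deg t := \sum_v \max(v(t), 0). \]
Since $h(t^2F, G) \geq h(F,G) - 2 \deg t$, the lemma will follow with $c := c_0 + 2 \deg t$ once we prove that
\begin{equation}\label{eq_height}
h(F,G) \geq \frac{q}{2}\, h(Q) - c_0.
\end{equation}
For $K = k(t)$, we have $S = \{0, \infty\}$ and $c_0 = 6$, so that $c = 8$.

Suppose first that $xz = y^2$.
After scaling, we may write $Q = (a^2, ab, b^2)$ with $a, b \in K$.
Then $(F,G) = (a^q + t b^q) \cdot (a^q, b^q)$, and hence $h(F,G) = q\, h(a,b) = \frac{q}{2} h(Q)$.

Suppose now that $xz \neq y^2$.
For every $v$, we define
\[ g_v := \min(v(F), v(G)) - q\, v(Q), \qquad r_v := v(xz - y^2) - 2 v(Q). \]
We have $r_v \geq 0$, and summing over all $v$ gives
\begin{equation}\label{eq_sums}
\sum_v g_v = q\, h(Q) - h(F,G), \qquad \sum_v r_v = 2 h(Q).
\end{equation}
The integers $g_v$ and $r_v$ are unaffected by scaling $Q$.
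In order to estimate them at a given $v$, we may therefore assume that $v(Q) = 0$.
Differentiating, we find
\[ dF = y^q\, dt, \qquad dG = z^q\, dt, \qquad d(F/t) = -x^q\, t^{-2}\, dt. \]
Recall that $v(f) \leq 1 + v(df)$ for every $f \in K$.
If $y$ or $z$ is a unit at $v$, the first two identities give $g_v \leq 1 + v(dt)$.
Otherwise $x$ is a unit at $v$, and the third identity gives $g_v \leq 1 + v(dt) - v(t)$.
It follows that $\sum_{v \in S} g_v \leq c_0$, and that $g_v \leq 1$ for $v \notin S$.

If $g_v = 1$, then both $F$ and $G$ vanish at $v$.
The identity
\[ (xz - y^2)^q = z^q F - y^q G \]
then shows that $r_v \geq 1$.
Consequently, $g_v \leq r_v$ for every $v \notin S$.
By \eqref{eq_sums}, we obtain $h(F,G) \geq (q-2) h(Q) - c_0$.
As $q \geq 4$, this implies \eqref{eq_height}.
\end{proof}

We deduce that the correspondence defined by $\lambda$ and $\Phi$ has no cycles in $\mathbb{P}^2(K)$.

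\begin{lemma}\label{lem_cycles}
In the situation of Lemma~\ref{lem_height}, suppose that $q > 2c + 2$.
Then there is no periodic sequence $(Q_i)_{i \geq 0}$ of nonzero vectors in $K^3$ such that $\lambda(Q_{i+1}) \in K^\times \cdot \Phi(Q_i)$ for all $i$.
\end{lemma}
\begin{proof}
Let $Q \in K^3$ be nonzero.
If $h(Q) \geq 1$, then Lemma~\ref{lem_height} and the choice of $q$ give $h(\Phi(Q)) > h(Q)$.
If $h(Q) = 0$, we still have $h(\Phi(Q)) \geq h(Q)$.
Since $\lambda$ is a linear map with coefficients in $k$, a sequence as in the statement therefore satisfies
\[ h(Q_{i+1}) \geq h(\lambda(Q_{i+1})) = h(\Phi(Q_i)) \geq h(Q_i). \]
By periodicity, equality holds throughout, and so $h(Q_i) = h(\Phi(Q_i)) = 0$ for all $i$.

After scaling, we may assume that $Q_i = (x_i, y_i, z_i) \in k^3$.
The two entries
\[ x_i^q t^2 + y_i^q t^3 \qquad \text{and} \qquad y_i^q + z_i^q t \]
of $\Phi(Q_i)$ are linearly dependent over $k$.
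As $t$ is transcendental over $k$, one of them must vanish.
In particular, every $Q_i$ is proportional to $(0,0,1)$ or to $(1,0,0)$.
Thus $y_{i+1} = 0$, which means that the two entries of $\lambda(Q_{i+1})$ are equal.
This is impossible, since $\Phi(Q_i)$ has exactly one nonzero entry.
\end{proof}

In higher dimension, the following two local estimates take the place of Lemma~\ref{lem_height}.
When we speak of a valuation $w$ of $L$ \emph{above} a prime divisor $D \subseteq X$, we normalize it so that its restriction to $K$ is $\ord_D$.
For a vector $P$ with entries in $L$, we again write $w(P)$ for the minimum of the valuations of its entries.

\begin{lemma}\label{lem_local}
Let $X$, $K$, $t_1$ and $t_2$ be as in Theorem~\ref{thm_groups}.(2).
There are a finite set $S$ of prime divisors of $X$, containing the poles of $t_1$ and $t_2$, and a constant $c \geq 0$ with the following property.
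Let $L/K$ be tame over $X$, let $w$ be a valuation of $L$ above a prime divisor $D$, and let $P = (x,y,z) \in L^3$ be nonzero.
Put
\[ F := x^p + t_1 y^p + t_2 z^p, \qquad G := y^p - t_1 z^p. \]
\begin{enumerate}
\item If $D \notin S$, then $\min(w(F), w(G)) = p\, w(P)$.
\item If $D \in S$, then $w(F) \leq p\, w(P) + c$ and $w(G) \geq p\, w(P) - c$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a prime divisor $D$, we denote by $A$ its local ring, by $\pi$ a uniformizer, and by $\kappa(D)$ the residue field.
As $X$ is normal and $k$ is perfect, $X$ is smooth over $k$ at the generic point of $D$.
The rational two-form $dt_1 \wedge dt_2$ is nonzero.
Hence, for all $D$ outside a finite set $S$, we have $t_1, t_2 \in A$, and $dt_1, dt_2$ are linearly independent in $\Omega_{A/k} \otimes_A \kappa(D)$.

Let $D \notin S$.
The kernel of the map $\Omega_{A/k} \otimes_A \kappa(D) \to \Omega_{\kappa(D)/k}$ is spanned by $d\pi$, so it cannot contain both $dt_1$ and $dt_2$.
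Therefore, the residues $\bar t_1, \bar t_2$ are not both $p$-th powers in $\kappa(D)$.
The same is true in the residue field of $w$, which is separable over $\kappa(D)$.
To prove (1), we may scale $P$ so that $w(P) = 0$.
Then $F$ and $G$ are integral at $w$.
Suppose that both have residue zero, so that
\[ \bar y^p = \bar t_1 \bar z^p, \qquad \bar x^p + \bar t_1 \bar y^p + \bar t_2 \bar z^p = 0. \]
If $\bar z = 0$, then $\bar y = \bar x = 0$, contrary to $w(P) = 0$.
If $\bar z \neq 0$, the first equation shows that $\bar t_1$ is a $p$-th power, and the second then shows that $\bar t_2$ is one as well.
This contradiction proves (1).

Now let $D \in S$.
Let $\partial_1, \partial_2$ be the partial derivatives with respect to $t_1, t_2$ in the given separating transcendence basis.
They extend uniquely to derivations of $L$.
We claim that there is an integer $a \geq 0$, independent of $L$ and $w$, such that
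\begin{equation}\label{eq_derivation}
w(\partial_i f) \geq w(f) - a \qquad \text{for all } f \in L \text{ and } i = 1,2.
\end{equation}
Since $\Omega_{A/k}$ is a finitely generated $A$-module, we can choose $a$ such that $\delta := \pi^a \partial_i$ maps $A$ into $\pi A$ for both values of $i$.
Let $B$ be the valuation ring of $w$, let $\mathfrak{m}$ be its maximal ideal, and let $e$ be the ramification index.
Then $\pi B = \mathfrak{m}^e$, so $\delta$ induces an $A$-linear derivation $B \to L/\mathfrak{m}^e$.
For a tamely ramified extension, the different equals $\mathfrak{m}^{e-1}$ and annihilates $\Omega_{B/A}$; see \cite[Chapter~III, Propositions~13 and~14]{Serre}.
It follows that $\mathfrak{m}^{e-1} \delta(B) \subseteq \mathfrak{m}^e$, that is, $\delta(B) \subseteq \mathfrak{m}$.
Writing a nonzero $f \in L$ as $\varpi^j u$, with $\varpi$ a uniformizer and $u$ a unit of $B$, we get
\[ \frac{\delta f}{f} = j\, \frac{\delta \varpi}{\varpi} + \frac{\delta u}{u} \in B. \]
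This proves \eqref{eq_derivation}.

As $S$ is finite, we may use the same $a$ for all $D \in S$.
Choose also $b \geq 0$ such that $\ord_D(t_i) \geq -b$ for all $D \in S$ and $i = 1,2$, and put $c := a + b$.
We have
\[ y^p = \partial_1 F, \qquad z^p = \partial_2 F, \qquad x^p = F - t_1\, \partial_1 F - t_2\, \partial_2 F. \]
In particular $F \neq 0$, and \eqref{eq_derivation} gives $p\, w(P) \geq w(F) - c$.
The bound for $w(G)$ follows from $w(t_1) \geq -c$.
\end{proof}

With these lemmas at hand, we turn to the statements from the introduction.

\begin{proof}[Proof of Theorem \ref{thm_groups}]
We start with (1).
As $k$ is perfect, the compositum $K\overline{k}$ is separable over $K$, so $t$ is not a $p$-th power in it.
Moreover, $\Gal(L\overline{k}/K\overline{k})$ is a subgroup of $\Gal(L/K)$.
We may therefore assume that $k$ is algebraically closed.
Let $c$ be the constant from Lemma~\ref{lem_height} and let $q > 2c+2$.
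For $K = k(t)$, this is the condition $q \geq 19$.

Let $L/K$ be a finite abelian extension of degree prime to $p$.
By the normal basis theorem, we have a decomposition into eigenspaces
\[ L = \bigoplus_\chi K \theta_\chi, \]
where $\chi$ runs through the characters $\Gal(L/K) \to k^\times$, and $\theta_\chi \in L^\times$ satisfies $\sigma(\theta_\chi) = \chi(\sigma) \theta_\chi$ for all $\sigma$.
The map $\chi \mapsto \chi^q$ is a permutation of the set of characters, and $\theta_\chi^q \in K^\times \theta_{\chi^q}$.

Let $P \in U(L)$ and write $P = \sum_\chi \theta_\chi Q_\chi$ with $Q_\chi \in K^3$.
The map $\lambda$ is linear, while $\Phi$ is additive and homogeneous of degree $q$.
Hence the equation $\lambda(P) = \Phi(P)$ becomes
\[ \sum_\chi \theta_\chi\, \lambda(Q_\chi) = \sum_\chi \theta_\chi^q\, \Phi(Q_\chi). \]
Comparing the components belonging to $\chi^q$, we obtain
\[ \lambda(Q_{\chi^q}) = \frac{\theta_\chi^q}{\theta_{\chi^q}}\, \Phi(Q_\chi) \qquad \text{for every } \chi. \]
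If $Q_\chi \neq 0$, then $\Phi(Q_\chi) \neq 0$ by Lemma~\ref{lem_height}, and so $Q_{\chi^q} \neq 0$.
In that case, $Q_\chi, Q_{\chi^q}, Q_{\chi^{q^2}}, \dots$ is a periodic sequence of the kind excluded by Lemma~\ref{lem_cycles}.
Thus all $Q_\chi$ vanish, and $P = 0$.

We now prove (2).
Fix an ample divisor $H$ on $X$.
For a prime divisor $D$, let $\deg D := D \cdot H^{\dim X - 1}$, which is a positive integer.
Let $S$ and $c$ be as in Lemma~\ref{lem_local}, and let $s$ be an integer with
\[ s > 2c \qquad \text{and} \qquad s > c \sum_{D \in S} \deg D. \]
Let $L/K$ be tame over $X$.
To a valuation $w$ of $L$ above $D$, with ramification index $e_w$ and residue degree $f_w$, we attach the weight $d_w := e_w f_w \deg D / [L:K]$.
The weights of the valuations above $D$ add up to $\deg D$.
For $f \in L^\times$, the divisor of the norm of $f$ has degree zero, which means that $\sum_w d_w\, w(f) = 0$.

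Suppose that $P = (x,y,z) \in U(L)$ is nonzero.
Applying the last formula to a nonzero entry of $P$, we find
\begin{equation}\label{eq_product}
\sum_w d_w\, w(P) \leq 0.
\end{equation}
In the notation of Lemma~\ref{lem_local}, the equations \eqref{eq_second} say that $F = x$ and $G = y - t_1^s x$.
We use them to bound $w(P)$ from below, for $w$ above a prime divisor $D$.

If $D \notin S$, then $t_1$ is integral at $w$, so that $p\, w(P) = \min(w(F), w(G)) \geq w(P)$.
Hence $w(P) \geq 0$.

If $D \in S$, then $w(P) \leq w(x) = w(F) \leq p\, w(P) + c$.
Hence $(p-1)\, w(P) \geq -c$.

Finally, as $t_1$ is transcendental over $k$, it has a pole $D_0$, which lies in $S$.
For $D = D_0$, the inequality $s > 2c$ gives
\[ w(t_1^s x) \leq p\, w(P) + c - s < p\, w(P) - c \leq w(G). \]
Since $y = G + t_1^s x$, it follows that $w(P) \leq w(y) = w(t_1^s x) \leq p\, w(P) + c - s$.
Hence $(p-1)\, w(P) \geq s - c$ in this case.

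Adding up these bounds, we arrive at
\[ (p-1) \sum_w d_w\, w(P) \geq s \deg D_0 - c \sum_{D \in S} \deg D > 0, \]
in contradiction with \eqref{eq_product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_abelian}]
Let $U$ be the group given by the first or the second part of Theorem~\ref{thm_groups}, according to the transcendence degree of $K$.
In the second case, we use any normal projective model $X$ of $K$.
Let $L/K$ be a finite abelian extension, and let $L'$ be the fixed field of the Sylow $p$-subgroup of $\Gal(L/K)$.
Then $L'/K$ is abelian of degree prime to $p$.
In a Galois extension, the ramification indices and residue degrees divide the degree, so in the second case $L'$ is tame over $X$.
Thus $U(L') = 0$ in both cases, and Lemma~\ref{lem_group} gives $U(L) = 0$.
We conclude that the origin is the only $K^{\ab}$-point of the smooth geometrically integral curve $U^0$.
In particular, $K^{\ab}$ is not large.

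A finite extension $M$ of $K^{\ab}$ has the form $K' K^{\ab}$ for a finite extension $K'$ of $K$.
Then $K'$ is a function field over $k$, and $M$ is an abelian extension of $K'$.
The curve just constructed for $K'$ has exactly one $M$-point, so $M$ is not large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_tame}]
Let $U$ be the group from Theorem~\ref{thm_groups}.(2).
Then $U(K^{\tame}) = 0$, and hence $U(K^{\tame}(p)) = 0$ by Lemma~\ref{lem_group}.
Therefore, the curve $U^0$ has exactly one point over each field between $K$ and $K^{\tame}(p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_closed}]
Choose a normal projective model $X$ of $K$.
If $L/K$ is a finite Galois extension with nilpotent Galois group, then its Sylow $p$-subgroup is normal.
The fixed field of this subgroup is Galois over $K$ of degree prime to $p$, and is thus tame over $X$.
Hence $L \subseteq K^{\tame}(p)$, and (1) follows from Theorem~\ref{thm_tame}.

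For (2), we take $M := K^{\tame}$, which is not large by Theorem~\ref{thm_tame}.
A finite Galois extension of $M$ of degree prime to $p$ is the base change of a Galois extension $L'/L$ of the same degree, for some finite extension $L$ of $K$ inside $M$.
As $L$ is tame over $X$, so is $L'$, and therefore $L' \subseteq M$.
This shows that $M$ has no nontrivial Galois extension of degree prime to $p$.
Since $M$ contains $\overline{k}$, Kummer theory implies that every element of $M$ is an $n$-th power for all $n$ prime to $p$.
Finally, the splitting field of a polynomial of degree less than $p$ is Galois over $M$ of degree dividing $(p-1)!$, and so it equals $M$.
\end{proof}

\end{document}
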